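\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\RR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\e}{\varepsilon}
\newcommand{\bu}{\bar u}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem*{nb}{Remark}

\title{\bf Construction of blow-up solutions with an exactly prescribed characteristic set for the semilinear wave equation in one space dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
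For the focusing wave equation with a power nonlinearity on the line, we determine all the configurations of characteristic points that a blow-up solution can have. Every locally finite set is exactly the characteristic set of some solution. At each of its points, the number of solitons and their center of mass are arbitrary, and the blow-up times only need to be spacelike separated. For a finite set, the data can be taken compactly supported. This answers two questions of C\^ote and Zaag. The proof rests on a gluing theorem: a curve which is locally a blow-up curve is the blow-up curve of a single solution, defined in the whole region below it.
\end{abstract}

\section{Introduction}

Our subject is the focusing wave equation on the line,
\begin{equation}\label{nlw}
\partial_t^2u=\partial_x^2u+|u|^{p-1}u,\qquad (u,\partial_tu)(0)=(u_0,u_1)\in H^1_{\rm loc}\times L^2_{\rm loc}(\R),
\end{equation}
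with $p>1$ and $u$ real. When the maximal solution is not global, we call it a blow-up solution (see Levine \cite{L} and Caffarelli and Friedman \cite{CF} for examples). Its domain is then $\{0\le t<T(x)\}$ for a $1$-Lipschitz function $T$, whose graph $\Gamma$ is the blow-up curve (see Alinhac \cite{A}). A point $x_0$ is non-characteristic if $T(x)\ge T(x_0)-\delta_0|x-x_0|$ near $x_0$ for some $\delta_0<1$. Such points form the set $\RR$, and $\cS=\R\setminus\RR$ is the characteristic set.

Throughout the paper, $a=\frac2{p-1}$. The behavior of $u$ at $(x_0,T(x_0))$ is expressed through the similarity variables
\[
w_{x_0}(y,s)=(T(x_0)-t)^{a}u(x,t),\qquad y=\frac{x-x_0}{T(x_0)-t},\qquad s=-\log(T(x_0)-t),
\]
the norm $\|(q_1,q_2)\|_{\mathcal H}^2=\int_{-1}^1\big(q_1^2+(1-y^2)(q_1')^2+q_2^2\big)(1-y^2)^a\,dy$, and the solitons
\[
\kappa(d,y)=\kappa_0\frac{(1-d^2)^{a/2}}{(1+dy)^a},\qquad |d|<1,\qquad \kappa_0^{p-1}=a(a+1).
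\]
The following description is due to Merle and Zaag \cite{MZ07,MZ08,MZ12a,MZ12b}, with the constant term in \eqref{zeta} obtained by C\^ote and Zaag \cite[Theorem 1]{CZ}. It was stated for data in the uniformly local space $H^1_{\rm loc,u}\times L^2_{\rm loc,u}$, and it carries over to \eqref{nlw} by finite speed of propagation.

\medskip
{\it (i) The set $\cS$ is locally finite. On $\RR$, the function $T$ is $C^1$ and $|T'|<1$. In particular,
\begin{equation}\label{strict}
|T(x)-T(x')|<|x-x'|\quad\text{for } x\ne x'.
\end{equation}

(ii) For each $x_0\in\R$, there are $k=k(x_0)\ge1$, $\theta=\theta(x_0)=\pm1$ and $\zeta_0=\zeta_0(x_0)\in\R$ such that
\begin{equation}\label{profile}
\Big\|(w_{x_0},\partial_sw_{x_0})(s)-\theta\Big(\sum_{i=1}^k(-1)^{i-1}\kappa(-\tanh\zeta_i(s)),0\Big)\Big\|_{\mathcal H}\to0\quad\text{as } s\to\infty,
\end{equation}
where, for some constants $\bar\alpha_i(p,k)$ with zero sum,
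\begin{equation}\label{zeta}
\zeta_i(s)=\Big(i-\frac{k+1}2\Big)\frac{p-1}2\log s+\bar\alpha_i(p,k)+\zeta_0 .
\end{equation}

(iii) One has $k(x_0)=1$ if and only if $x_0\in\RR$. In that case, $T'(x_0)=-\tanh\zeta_0$ and \eqref{profile} holds in $H^1\times L^2(-1,1)$. The sign $\theta$ is locally constant on $\RR$.}
\medskip

Conversely, C\^ote and Zaag proved that each of these multi-solitons occurs \cite[Theorem 2]{CZ}:

\medskip
{\it (iv) For all $k\ge2$ and $\zeta\in\R$, some blow-up solution has $k(0)=k$ and $\zeta_0(0)=\zeta$.}
\medskip

By juxtaposing such solutions, they obtained $\cS\supset\{x_n\}$ and $T(x_n)=T_n$ whenever the backward light cones are disjoint, that is, when
\begin{equation}\label{sep}
T_n+T_{n+1}<x_{n+1}-x_n .
\end{equation}
They left open whether one can have $\cS=\{0\}$, or $\cS=\{x_n\}$. Hamza and Zaag raised the same two questions for perturbed equations in \cite{HZ13}. Behind them lies a more general one:

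\medskip
{\it Which sets are the characteristic set of a solution, and which values can $T$, $k$, $\zeta_0$ and $\theta$ take on that set?}
\medskip

Our main result is the complete answer.

\begin{thm}[All possible configurations of characteristic points]\label{main}
Let $S\subset\R$, and consider any map $(\hat T,\hat k,\hat\zeta,\hat\theta):S\to(0,\infty)\times\{2,3,\dots\}\times\R\times\{\pm1\}$. Equation \eqref{nlw} has a blow-up solution with
\[
\cS=S\qquad\text{and}\qquad (T,k,\zeta_0,\theta)=(\hat T,\hat k,\hat\zeta,\hat\theta)\ \text{ on } S
\]
if and only if $S$ is locally finite and any two consecutive points $x<x'$ of $S$ satisfy
\begin{equation}\label{cond}
|\hat T(x')-\hat T(x)|<x'-x\qquad\text{and}\qquad \hat\theta(x')=(-1)^{\hat k(x)-1}\hat\theta(x).
\end{equation}
If $S$ is finite, the data can be chosen in $H^1\times L^2(\R)$ with compact support.
\end{thm}

\begin{nb}
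The sum of the blow-up times in \eqref{sep} has become their difference in \eqref{cond}, so the light cones may overlap as much as \eqref{strict} allows. The second condition in \eqref{cond} only fixes the signs, up to the symmetry $u\mapsto-u$.
\end{nb}

\begin{nb}
For infinite $S$, the theorem cannot hold in $H^1_{\rm loc,u}\times L^2_{\rm loc,u}$. Indeed, data in that space give $\inf T>0$, while $S=\mathbb N$ and $\hat T(n)=\frac1{n+2}$ are allowed above. A sufficient condition for uniformly local data is given at the end of Section \ref{secpres}. We do not know the optimal one.
\end{nb}

Theorem \ref{main} comes from a gluing principle. Let $\Gamma$ be the graph of a function $T$ satisfying \eqref{strict}, and let $D=\{(x,t)\in\R^2\mid t<T(x)\}$. A {\it local blow-up solution} at $z\in\Gamma$ is a solution of locally finite energy in $D\cap O$, for some open set $O\ni z$, which is unbounded near every point of $\Gamma\cap O$.

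\begin{thm}[Being a blow-up curve is a local property]\label{glue}
Let $T:\R\to\R$ satisfy \eqref{strict}, and assume that there is a local blow-up solution $u_z$ at every $z\in\Gamma$. Let $N\subset\Gamma$ be locally finite. Then there is a solution $u$ in the whole of $D$ which is unbounded near every point of $\Gamma$, and which coincides with $u_z$ or $-u_z$ near each $z\in N$. In particular, if $T>0$, then $\Gamma$ is the blow-up curve of a solution of \eqref{nlw}.
\end{thm}

No compatibility is required between the different $u_z$. For smooth curves, local blow-up solutions were constructed by Killip and Vi\c san \cite[Theorem 1.1]{KV}:

\medskip
{\it (v) If $T\in C^\infty(\R)$ and $\sup|T'|<1$, there is a smooth solution in a one-sided neighborhood of $\Gamma$ such that $(T(x)-t)^au(x,t)\to\kappa_0(1-T'(x)^2)^{a/2}$ as $t\uparrow T(x)$, for all $x$.}
\medskip

This allows us to prescribe the curve itself, away from its corners.

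\begin{cor}[Prescribing the blow-up curve]\label{curve}
Let $S$ be locally finite and assume \eqref{cond}. Let $T_*:\R\to(0,\infty)$ be continuous, equal to $\hat T$ on $S$, and $C^\infty$ with $|T_*'|<1$ outside $S$. Then, for any open set $O\supset S$, there is a solution with $\cS=S$, with $(T,k,\zeta_0,\theta)=(\hat T,\hat k,\hat\zeta,\hat\theta)$ on $S$, and with $T=T_*$ outside $O$. It exists for all negative times.
\end{cor}

\begin{nb}
For $S=\emptyset$, this says that every smooth spacelike graph in $\{t>0\}$ is the blow-up curve of a solution with data at $t=0$. The solution in (v) need not be defined on any whole line $t=\text{const}$, as pointed out in \cite{KV}.
\end{nb}

The construction of \cite{CZ} has been extended to perturbed equations by Hamza and Zaag \cite{HZ13,HZ19}, and Merle and Zaag \cite{MZ18} built a solution with an isolated characteristic point in two dimensions. We refer to Zaag \cite{Z} for a recent survey. On the non-characteristic side, blow-up on a prescribed spacelike surface goes back to Kichenassamy and Littman \cite{KL}. Besides \cite{KV}, see Cazenave, Martel and Zhao \cite{CMZ}, and Kadar and Li \cite{KaLi} for all powers and dimensions. Those solutions are constructed near the surface.

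The difficulty in Theorem \ref{glue} is that a local solution, continued backward in time, may blow up again. We use $x$ as the evolution variable instead, which makes the equation defocusing. The curve $\Gamma$ becomes a moving boundary carrying the condition $u=\pm\infty$, and the data entering from the past act as a control. A point $z\in\Gamma$ is then crossed in three moves:

\medskip
- We show that two solutions with the same blow-up curve and the same sign differ by a function of finite energy. The solution built so far is thus a perturbation of $\pm u_z$, possibly a large one.

\medskip
- We propagate this perturbation up to $z$, thanks to the convexity of the potential energy. It stays bounded, so it becomes small after rescaling.

\medskip
- We remove it just before $z$ by an exact control argument.

\medskip
Exchanging $x$ and $t$ is a classical device in one-dimensional control theory (see for instance Zuazua \cite{Zu}), and the third move adapts Russell's derivation of controllability from decay \cite{R}. We also use the conformal straightening of $\Gamma$ from \cite{KV}, weights in the spirit of Alinhac \cite{A2}, and the fact that a sign condition excludes characteristic points \cite{CF,MZ12a}. The multi-solitons themselves are those of (iv).

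\medskip
Section \ref{secloc} describes a solution near its blow-up curve, and Section \ref{secside} prepares the three moves. Theorem \ref{glue} is proved in Section \ref{secglue}, then Corollary \ref{curve} and Theorem \ref{main} in Section \ref{secpres}.

\section{Refined behavior near the blow-up curve}\label{secloc}

After introducing null coordinates, we describe the solutions which are close to the ODE solution. We then show that every blow-up point is approached, on each side, through rescaled solutions of this kind.

\subsection{Null coordinates}

Set $f(u)=|u|^{p-1}u$, $F(u)=\frac{|u|^{p+1}}{p+1}$, $X=\frac{x-t}2$ and $Y=\frac{x+t}2$. The equation becomes
\begin{equation}\label{null}
u_{XY}+f(u)=0 .
\end{equation}
It has the solution $u_*=\kappa_0(X-Y)^{-a}$. It is invariant under translations, under the reflection $(X,Y)\mapsto(-Y,-X)$, which is $x\mapsto-x$, and under
\begin{equation}\label{scal}
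u\mapsto\pm(\lambda\mu)^{a/2}u(\lambda X,\mu Y),\qquad\lambda,\mu>0 .
\end{equation}
The words left, right, top and bottom refer to the $(X,Y)$ plane, and rectangles have sides parallel to its axes. Under \eqref{strict}, $\Gamma$ is the graph of a continuous increasing function $h$ on an interval $(X_-,X_+)$, and $h$ tends to $\pm\infty$ at $X_\pm$ if $X_\pm$ is finite. With $h=\pm\infty$ beyond $X_\pm$, we have $D=\{Y<h(X)\}$. We write
\[
\sigma=h(X)-Y .
\]

A solution is a continuous $H^1_{\rm loc}$ function satisfying \eqref{null}. Equivalently, on each rectangle,
\[
u(X,Y)=u(X,Y_1)+u(X_1,Y)-u(X_1,Y_1)-\int_{X_1}^X\int_{Y_1}^Yf(u),
\]
with $u(\cdot,Y_1)$ and $u(X_1,\cdot)$ in $H^1$. Thus $u_X$ is locally the sum of a continuous function and an $L^2$ function of $X$, and likewise for $u_Y$. In particular, the traces on horizontal and vertical segments are $H^1$, and those on $t=\text{const}$ are locally in $H^1\times L^2$. Two solutions which agree along a horizontal or vertical segment glue into a solution. Compatible $H^1$ data on two adjacent sides of a rectangle determine a unique solution, by Picard iteration, as long as it remains bounded (Goursat problem).

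If $v_{XY}+\partial_vG(X,Y,v)=0$, then for any weights $\alpha$ and $\beta$,
\begin{equation}\label{id}
\begin{gathered}
\partial_X\Big[\frac\beta2v_Y^2+\alpha G\Big]+\partial_Y\Big[\frac\alpha2v_X^2+\beta G\Big]=\cB,\\
\cB:=\frac{\alpha_Y}2v_X^2+\frac{\beta_X}2v_Y^2+(\alpha G)_X+(\beta G)_Y,
\end{gathered}
\end{equation}
where the last two derivatives are taken with $v$ frozen. The defocusing character appears as follows.

\begin{lem}[The sideways Goursat problem]\label{goursat}
Any compatible $H^1$ data on the left and bottom sides of a rectangle give a solution in the whole rectangle.
\end{lem}
\begin{proof}
For $\alpha=\beta=1$ and $G=F(u)\ge0$, we have $\cB=0$. Hence $\int u_X^2\,dX$ is bounded on all horizontal segments in terms of the data, and $u$ remains bounded.
\end{proof}

Take a blow-up point as the origin. The inequality $\|(1-y^2)^{a/2}q\|_{L^\infty}\le C\|(q,0)\|_{\mathcal H}$ of \cite[Lemma 2.2]{MZ07} turns \eqref{profile} into
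\begin{equation}\label{exp}
(4X|Y|)^{a/2}u(X,Y)=\theta\kappa_0\sum_{i=1}^k(-1)^{i-1}\cosh^{-a}(\xi-\zeta_i(s))+o(1)
\end{equation}
as $(X,Y)\to0$ in the backward cone $\{Y<0<X\}$, where $\xi=\frac12\log\frac X{|Y|}$ and $s=-\log(X-Y)$. So $u$ is unbounded near every point of $\Gamma$. At a characteristic point, it is unbounded both from above and from below.

Statements (i)--(iii) and \eqref{exp} also apply to a local blow-up solution at $(x_0,T(x_0))$. Indeed, for $t_0$ slightly below $T(x_0)$, \eqref{strict} shows that it is defined on a segment of $\{t=t_0\}$ slightly larger than the section of the light cone. Extend these Cauchy data to compactly supported ones. Near $(x_0,T(x_0))$, the resulting maximal solution agrees with the local one on their common domain. Since each is unbounded near every point of its own curve, the two curves agree there too.

\subsection{Solutions close to the ODE solution}

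\begin{defi}[Flat solutions and tangent fields]\label{defflat}
Let $\ell=\ell_1(X)+\ell_2(Y)$ be a free wave whose Cauchy data at $t=-1$ are supported in $\{|x|\le10\}$ and have norm at most $\e$ in $H^1\times L^2$. The maximal solution in $\{t\ge-1\}$ with the same data as $u_*+\ell$ is called \emph{$\e$-flat}.

Let $\bu$ be a positive solution on a bounded set $\Omega\subset D$. A \emph{tangent field of cost $\Lambda$} is a positive continuous function $r$ on $\overline\Omega$, equal to $h'$ on $\Gamma\cap\overline\Omega$, such that
\begin{equation}\label{field}
|\partial_X\log r|\le g_1(X),\quad|\partial_Y\log r|\le g_2(Y),\quad|(\partial_X+r\partial_Y)\log\bu|\le g_1(X)+r\,g_2(Y)
\end{equation}
for some $g_1,g_2\ge0$ with $\|g_1\|_{L^1}+\|g_2\|_{L^1}\le\Lambda$.
\end{defi}

Under \eqref{scal}, $r$ is multiplied by $\lambda/\mu$ and the cost does not change.

\begin{prop}[Structure of flat solutions]\label{flat}
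For $\e$ small, an $\e$-flat solution $\bu$ blows up on a $C^1$ curve with $h(X)=X+O(\e)$ and $h'=1+O(\e)$. In $D\cap\{t\ge-1\}$, we have $\bu=\kappa_0\phi^{-a}+\ell$, where $\phi$ is $C^1$ and
\[
0<\phi\le1,\qquad\phi_X=1+O(\e),\qquad\phi_Y=-1+O(\e),\qquad\phi=(1+O(\e))\sigma .
\]
On the part of this set where $|X|,|Y|\le10$, the function $r=-\phi_X/\phi_Y$ is a tangent field of cost $O(\e)$. The constants depend only on $p$.
\end{prop}
\begin{proof}
See Appendix \ref{app}.
\end{proof}

\subsection{Behavior outside the backward light cone}

Let $u$ be a local blow-up solution at the origin, which may be characteristic or not. For small $\mu>0$, we set
\begin{equation}\label{deflam}
\begin{gathered}
\varrho(\mu)=e^{-2\zeta_1(|\log\mu|)}=c\,|\log\mu|^{\frac{(k-1)(p-1)}2},\qquad\lambda=\lambda(\mu)=\frac\mu{\varrho(\mu)},\\
u^\mu(X,Y)=\theta(\lambda\mu)^{a/2}u(\lambda X,\mu Y).
\end{gathered}
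\end{equation}
This is the rest frame of the first soliton. Note that $\varrho$ is nonincreasing and that $\lambda\le C\mu$. The next statement is close to the analysis in \cite{MZ12b}. We derive the form we need directly from \eqref{exp}.

\begin{prop}[Flatness on the left of a blow-up point]\label{resc}
In the triangle $\cT=\{X>-2,\ Y<-\frac18,\ X-Y\le1\}$, the function $u^\mu$ and its blow-up curve coincide with those of an $\e(\mu)$-flat solution, where $\e(\mu)\to0$ as $\mu\to0$.
\end{prop}

\begin{proof}
By finite speed of propagation, it suffices to prove that the Cauchy data of $u^\mu-u_*$ on the base of $\cT$ tend to $0$ in $H^1\times L^2$. This base is covered by the interiors of finitely many rectangles $K=[X_1,X_2]\times[Y_1,Y_2]$ with $Y_2<\min(X_1,0)$ and $X_2>0$. Fix one of them. By \eqref{exp}, we may also fix $\delta>0$ such that
\begin{equation}\label{crit}
|u^\mu|\le C(X|Y|)^{-a/2}\quad\text{for }0<X\le\delta/\lambda,\ \ -\delta/\mu\le Y<0 .
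\end{equation}
For a function $g$ on $[-\delta/\mu,Y_2]$, put $\|g\|=\sup|Y|^{a/2}|g(Y)|$.

\medskip
\emph{Step 1: We have $\|(u^\mu-u_*)(X_2,\cdot)\|\to0$.} Consider sequences $\mu\to0$ and $Y\in[-\delta/\mu,Y_2]$. At the point $(\lambda X_2,\mu Y)$,
\[
e^{2(\xi-\zeta_1(s))}=\frac{X_2}{|Y|}\Big(\frac s{|\log\mu|}\Big)^{\frac{(k-1)(p-1)}2}.
\]
If $Y$ stays bounded, then $s=|\log\mu|+O(1)$. Only the first soliton contributes to \eqref{exp}, which gives $u^\mu=\kappa_0(X_2+|Y|)^{-a}+o(1)$. If $Y\to-\infty$, then $|Y|^{a/2}u_*\to0$, and we need the same for $u^\mu$. When $\mu Y\to0$, this follows from \eqref{exp}, since $s\le|\log\mu|$ gives $\xi-\zeta_i(s)\to-\infty$ for all $i$. When $\mu Y$ stays away from $0$, $u$ is bounded at the point, so $|Y|^{a/2}u^\mu=O(\lambda^{a/2})$.

\medskip
\emph{Step 2: Crossing the light cone.} We read \eqref{null} as an ODE in $X$ for the norm $\|\cdot\|$:
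\[
\partial_Xu^\mu(X,Y)=\partial_Xu^\mu(X,-\delta/\mu)-\int_{-\delta/\mu}^Yf(u^\mu(X,Y'))\,dY' .
\]
Since $pa/2=1+a/2$, the integral operator is Lipschitz on bounded sets, uniformly in $\mu$. The norm of the first term on the right is $O(\lambda^{(a+1)/2})$ in $L^2(X_1,X_2)$. The function $u_*$ satisfies the same ODE with a first term of norm $O(\mu^{1+a/2})$, and $\|u_*(X,\cdot)\|$ is bounded on $[X_1,X_2]$. By Step 1 and Gronwall's lemma, the solution of the ODE issued from $X_2$ exists down to $X_1$, and it converges to $u_*$ uniformly. It is bounded and agrees with $u^\mu$ where the latter is defined, so the blow-up curve does not meet the interior of $K$. The ODE also gives $\sup_Y|\partial_X(u^\mu-u_*)|\to0$ in $L^2(X_1,X_2)$.

Finally, on $K$,
\[
\partial_Yu^\mu(X,Y)=\partial_Yu^\mu(\delta/\lambda,Y)+\int_X^{\delta/\lambda}f(u^\mu(X',Y))\,dX' .
\]
The first term tends to $0$ in $L^2(Y_1,Y_2)$. By \eqref{crit}, and since $X_2$ may be taken arbitrarily large, the second converges uniformly to $\int_X^\infty f(u_*)\,dX'=\partial_Yu_*$. This proves the proposition.
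\end{proof}

\begin{cor}[A tangent field up to the blow-up point]\label{ext}
Assume $\theta=1$. There is $Y^\flat\in(-1,0)$ such that, on $\Omega=D\cap\{X\le0,\ Y\ge Y^\flat\}$,
\begin{equation}\label{size}
u>0\qquad\text{and}\qquad u^{p-1}\asymp\varrho(|Y|)\,\sigma^{-2}.
\end{equation}
Moreover, $h^{-1}(-\mu)\sim-\lambda(\mu)$, and there is a single function $r$ which is a tangent field of cost $o(|\log\mu|)$ on $\Omega\cap\{Y\le-\mu\}$, as $\mu\to0$.
\end{cor}

\begin{proof}
The first assertions follow from Propositions \ref{flat} and \ref{resc} with $\mu=|Y|$. Let $\mu_j=2^{-j}$. On $D\cap\{X\le0,\ -\mu_j\le Y\le-\mu_j/4\}$, the same propositions give a tangent field $r_j=(1+o(1))\varrho(\mu_j)$, with majorants $g_{1,j},g_{2,j}$ of cost $o(1)$. Take a smooth partition of unity $\chi_j(Y)=\chi(Y/\mu_j)$, with $\chi\ge0$ supported in $[-1,-\frac14]$, and set $r=\sum\chi_jr_j$. Since $\varrho(\mu_{j+1})/\varrho(\mu_j)\to1$, we have
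\[
\sum\chi_j'r_j=\sum\chi_j'(r_j-r)=o(r/|Y|).
\]
Hence \eqref{field} holds with $g_1=\sum g_{1,j}$ and $g_2=\sum g_{2,j}+o(1/|Y|)$. On $\{Y\le-\mu_J\}$, only the indices $j\le J$ are needed, and the cost is $o(J)$.
\end{proof}

Applying \eqref{size} to $\pm u$ and to its reflection, whose solitons come in the reverse order, we obtain for small $x>0$
\begin{equation}\label{signs}
\theta(-x)=\theta(0),\qquad\theta(x)=(-1)^{k(0)-1}\theta(0).
\end{equation}

\section{Sideways evolution along a given blow-up curve}\label{secside}

Each of the three subsections prepares one of the moves described in the introduction.

\subsection{Two solutions with the same blow-up curve}

\begin{prop}[Finite relative energy]\label{comp}
Let $u$ and $\bu$ be local blow-up solutions at a non-characteristic point $z$ of the same curve $\Gamma$, with the same sign $\theta$. Then there are points $(X_0,Y_0)\in\Gamma$ arbitrarily close to $z$ such that $(u-\bu)(\cdot,Y_0)$ belongs to $H^1(X_0,X_0+\delta)$ for some $\delta>0$ and vanishes at $X_0$.
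\end{prop}

\begin{proof}
By (iii), the rescaling \eqref{deflam} is the same for both solutions. By Proposition \ref{resc}, we may assume that both are $\e$-flat, with $\e$ as small as we wish, and work near a point of $\Gamma\cap\cT$. Use the coordinates $\sigma=h(X)-Y$ and $\tau=h(X)+Y$. By Proposition \ref{flat}, $q=u-\bu$ satisfies
\begin{equation}\label{eqq}
|Lq|\le C\e\sigma^{-2}|q|,\qquad L=\partial_\sigma^2-\partial_\tau^2-c_*\sigma^{-2},\qquad c_*=p\kappa_0^{p-1}=(a+1)(a+2).
\end{equation}
Put $\mathcal N_\gamma(\varphi)=\iint\sigma^\gamma(|\nabla\varphi|^2+\sigma^{-2}\varphi^2)$.

\medskip
\noindent\emph{Claim.} If $0\le\gamma\le2a+2$, $\varphi$ has bounded support and $\mathcal N_\gamma(\varphi)<\infty$, then
\[
\mathcal N_\gamma(\varphi)\le C(p)\iint\sigma^{\gamma+2}(L\varphi)^2 .
\]

We first conclude from the Claim. Suppose that $\mathcal N_\gamma(q)$ is finite over a neighborhood of our point. This is true for $\gamma=2a+2$, by Proposition \ref{flat}. Let $\chi$ be a cut-off supported in that neighborhood and equal to $1$ near the point, and let $\varphi=(\sigma+\delta)^{-\eta}\chi q$ with $0<\eta<1$. By \eqref{eqq},
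\[
\sigma|L\varphi|\le C(\e+\eta)\big(|\varphi_\sigma|+\sigma^{-1}|\varphi|\big)+C_\chi\big(|\nabla q|+|q|\big)\mathbf 1_{\operatorname{supp}\chi}.
\]
If $\e$ and $\eta$ are small in terms of $p$, the Claim bounds $\mathcal N_\gamma(\varphi)$ uniformly as $\delta\to0$. So $\mathcal N_{\gamma-2\eta}(q)$ is finite over a smaller neighborhood. After finitely many steps, $\mathcal N_0(q)$ is finite near the point. By Fubini's theorem, $\int(q_X^2+\sigma^{-2}q^2)\,dX<\infty$ on almost every horizontal line there, which gives the result.

It remains to prove the Claim. By a cut-off near $\sigma=0$ and mollification, we may assume that $\varphi\in C_c^\infty(\{\sigma>0\})$. Integration by parts gives
\begin{align*}
-\frac2{\gamma+1}\iint\sigma^{\gamma+1}\varphi_\sigma L\varphi&=\iint\sigma^\gamma\Big(\varphi_\sigma^2+\varphi_\tau^2-c_*\frac{\gamma-1}{\gamma+1}\frac{\varphi^2}{\sigma^2}\Big),\\
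-\iint\sigma^\gamma\varphi L\varphi&=\iint\sigma^\gamma\Big(\varphi_\sigma^2-\varphi_\tau^2+\Big(c_*-\frac{\gamma(\gamma-1)}2\Big)\frac{\varphi^2}{\sigma^2}\Big).
\end{align*}
By Hardy's inequality $\int\sigma^\gamma\varphi_\sigma^2\ge\frac{(\gamma-1)^2}4\int\sigma^{\gamma-2}\varphi^2$, the sum of the right-hand sides is at least
\[
\frac{(2a+3)^2-\gamma^2}{2(\gamma+1)}\iint\sigma^{\gamma-2}\varphi^2 .
\]
The first identity then controls the gradient, and the Cauchy--Schwarz inequality gives the Claim.
\end{proof}

\subsection{Propagating a large perturbation}

We now work in triangles
\[
\Delta=D\cap\{Y\ge Y_0,\ X\le X_1\},\qquad X_0=h^{-1}(Y_0),\qquad Y_1=h(X_1),
\]
where $h$ is $C^1$ with $h'>0$ on $[X_0,X_1)$. Solutions of the form $\bu+v$ will be obtained as limits of the regular problems
\begin{equation}\label{reg}
v_{XY}+f(U+v)-f(U)=0\ \text{ in }\Delta,\qquad v=0\ \text{ on }\Gamma,\qquad v(\cdot,Y_0)=v_0 .
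\end{equation}
Here $U$ is a bounded approximation of $\bu$, and $v_0\in H^1(X_0,X_1)$ vanishes at $X_0$. Problem \eqref{reg} is the Volterra equation
\begin{equation}\label{volt}
v(X,Y)=v_0(X)-v_0(h^{-1}(Y))-\int_{h^{-1}(Y)}^X\int_{Y_0}^Y\big(f(U+v)-f(U)\big),
\end{equation}
so it has a unique solution, which continues in $Y$ as long as it is bounded.

Suppose that $\alpha,\beta,G\ge0$ in \eqref{id}, that $G$ vanishes with $v$, and that $\beta\le\alpha h'$ on $\Gamma$. Since $v_X=-h'v_Y$ on $\Gamma$, the outgoing flux there is $\frac12h'(\alpha h'-\beta)v_Y^2\,dX\ge0$. Integrating \eqref{id} over $\Delta\cap\{X\le X',\ Y\le Y'\}$, we get
\begin{equation}\label{flux}
\int_{Y=Y'}\frac\alpha2v_X^2\,dX+\int_{X=X'}\frac\beta2v_Y^2\,dY\le\int_{Y=Y_0}\Big(\frac\alpha2v_X^2+\beta G\Big)dX+\iint\cB .
\end{equation}

\begin{prop}[Reaching a blow-up point with large data]\label{large}
Let $\bu$ be a local blow-up solution at the origin with $\theta=1$. Take $X_1=0$ and $Y_0\in[Y^\flat,0)$, with $Y^\flat$ as in Corollary \ref{ext}. For any $v_0\in H^1(X_0,0)$ with $v_0(X_0)=0$, there is a bounded $v$ such that $\bu+v$ is a solution in $\Delta$, $v(\cdot,Y_0)=v_0$, and the function
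\begin{equation}\label{mor}
M(X)=\int_{Y_0}^{h(X)}\sigma\,\bu^{2p-2}v^2\,dY
\end{equation}
is integrable near $X=0$.
\end{prop}

\begin{proof}
Consider \eqref{reg} with $U=\min(\bu,n)$, $n\ge2$, and set $G=F(U+v)-F(U)-f(U)v$. The constants below do not depend on $n$. By homogeneity and the strict convexity of $F$,
\begin{equation}\label{G}
G\asymp(U+|v|)^{p-1}v^2,\qquad|U\partial_UG|=|(p+1)G-v\partial_vG|\le CG .
\end{equation}

\emph{Step 1: Energy estimate.} Fix $Y'<0$, and let $r,g_1,g_2$ be given by Corollary \ref{ext} on $\{Y\le Y'\}$. Take
\[
\alpha=\exp\Big(-C_0\int_{X_0}^Xg_1-C_0\int_{Y_0}^Yg_2\Big),\qquad\beta=r\alpha .
\]
For $C_0=C_0(p)$ large, \eqref{field} and \eqref{G} give $\alpha_Y\le0$, $\beta_X\le0$ and
\[
(\alpha G)_X+(\beta G)_Y\le(C+1-C_0)\,\alpha\,(g_1+rg_2)\,G\le0 .
\]
The bottom integral in \eqref{flux} is bounded, by \eqref{size} and Hardy's inequality. Since the cost is $o(|\log|Y'||)$, we obtain
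\begin{equation}\label{grow}
\int v_X^2(X,Y')\,dX\le C|Y'|^{-1/2},\qquad v^2(X,Y')\le C|h^{-1}(Y')|\,|Y'|^{-1/2}\le C|Y'|^{1/2}.
\end{equation}
We also obtain a bound for $\int v_Y^2\,dY$ on the vertical segments of $\{Y\le Y'\}$. In particular, $v$ exists in all of $\Delta$.

\medskip
\emph{Step 2: A space-time estimate.} By \eqref{size} and \eqref{grow}, there is $Y_0'\in(Y_0/2,0)$ such that $|v|\le1\le U/2$ for $Y\ge Y_0'$. In that region,
\[
\partial_UG=f(U+v)-f(U)-f'(U)v\asymp U^{p-2}v^2 .
\]
Moreover, $\bu_X=\bu_X(X,Y_0)-J$, where $J=\int_{Y_0}^Y\bu^p\,dY'\ge c\,\sigma\bu^p$, as we see from \eqref{size} on $[Y-\sigma,Y]$. Use \eqref{flux} from the level $Y_0'$, with $\beta=0$ and $\alpha=\exp\big(C_1\int_X^0|\bu_X(X',Y_0)|\,dX'\big)$. For $C_1$ large, $\cB\le-\mathbf 1_{\{\bu<n\}}J\,\partial_UG$. Therefore
\[
\iint_{\{Y\ge Y_0',\ \bu<n\}}\sigma\,\bu^{2p-2}v^2\le C .
\]

By Step 1 and Ascoli's theorem, a subsequence converges locally uniformly as $n\to\infty$, and the bounds pass to the limit. The range $Y\le Y_0'$ gives a bounded contribution to $M(X)$ for $X$ near $0$, so the proof is complete.
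\end{proof}

\subsection{Removing a small perturbation}

Set $\|v\|_\Delta^2=\sup_Y\int v_X^2\,dX+\sup_X\int v_Y^2\,dY$, the integrals being taken on the segments of $\Delta$.

\begin{prop}[Exact control]\label{control}
There are $\vartheta\in(0,\frac1{10})$, $\e_1>0$ and $C>0$ with the following property. Let $\bu$ be $\e_1$-flat. Take $Y_0=-1$, $X_1=-\frac12$ and $I=(X_0,X_0+\vartheta)$, and let $\|g\|_{L^2(I)}\le\e_1$. Then there is $v\in C(\overline\Delta)$, vanishing on $\Gamma$, such that $\bu+v$ is a solution in $\Delta$ and
\[
v_X(\cdot,Y_0)=g\ \text{ on }I,\qquad v=0\ \text{ for }Y\ge Y_1-\vartheta,\qquad\|v\|_\Delta\le C\|g\|_{L^2(I)} .
\]
\end{prop}

\begin{proof}
Consider \eqref{reg} with $U=\kappa_0\psi^{-a}+\ell$, where $\psi=\phi+\delta$ and $0<\delta\le\vartheta/3$. It suffices to prove the statement for this problem uniformly in $\delta$, since Ascoli's theorem then lets $\delta\to0$. We call $v_X(\cdot,Y_0)$ the bottom trace of $v$ and $v_Y(X_1,\cdot)$ its right trace, and we put $I'=(Y_1-\vartheta,Y_1)$. The parameters will satisfy $\e_1\ll\eta\ll\vartheta\ll1$.

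\medskip
\emph{Step 1: Decay for differences.} Let $v^1$ and $v^2$ be solutions with $\|v^i\|_\Delta\le\eta$. Then $q=v^1-v^2$ satisfies $q_{XY}+Vq=0$, where $V=\int_0^1f'(U+v^2+\tau q)\,d\tau$. By Proposition \ref{flat}, $V\asymp\psi^{-2}$ and
\[
|V_X+2V/\psi|+|V_Y-2V/\psi|\le C\eta\,\psi^{-3}+Ce\,\psi^{-2},
\]
where $e=|\nabla\ell|+|\nabla v^1|+|\nabla v^2|$ satisfies $\|e\|_{L^2(\Delta)}\le C\eta$. Apply \eqref{flux} to $q$ with
\[
G=\tfrac12Vq^2,\qquad\alpha=X-X_0+\vartheta,\qquad\beta=\tfrac12(Y-Y_0+\vartheta).
\]
We do have $\beta\le\alpha h'$ on $\Gamma$. Since $\psi=(X-X_0)-(Y-Y_0)+\delta+O(\e_1\alpha)$, we also have $\frac32\psi-2\alpha+2\beta\le-\frac\alpha2+O(\e_1\alpha)$. Hence
\[
\cB=\tfrac12q^2\big(\tfrac32V+\alpha V_X+\beta V_Y\big)\le-c\,\alpha\psi^{-3}q^2+Ce\,\psi^{-2}q^2 .
\]
Let
\[
\mathcal M=\sup_Y\int\alpha q_X^2\,dX+\sup_X\int\beta q_Y^2\,dY+\iint\alpha\psi^{-3}q^2 .
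\]
Since $q^2\le C\psi\mathcal M/\vartheta$, the Cauchy--Schwarz inequality gives $\iint e\,\psi^{-2}q^2\le C\eta\mathcal M/\vartheta$, and this term can be absorbed. On the bottom side, $\beta=\vartheta/2$ and Hardy's inequality applies. Thus
\[
\mathcal M\le C\int\alpha\,q_X^2(X,Y_0)\,dX,
\]
with $C$ independent of $\vartheta$. For $\vartheta$ small, this has two consequences:

\smallskip
(a) $\|q\|_\Delta\le C_\vartheta\|q_X(\cdot,Y_0)\|_{L^2}$;

(b) if $q_X(\cdot,Y_0)$ vanishes outside $I$, then $\|q_Y(X_1,\cdot)\|_{L^2(I')}\le\frac12\|q_X(\cdot,Y_0)\|_{L^2}$.
\smallskip

\noindent For (b), note that $\alpha\le2\vartheta$ on $I$, while $\beta\ge\frac15$ on $I'$.

Estimate (a) holds on each $\Delta\cap\{Y\le Y'\}$. With $v^2=0$ and a continuity argument in $Y'$, it shows that every small bottom trace gives a small solution in all of $\Delta$. By reflection, the same problem can be solved from any small right trace, and (a), (b) hold with the two sides exchanged.

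\medskip
\emph{Step 2: Alternating corrections.} Start from $v^0=0$. For $n$ even, let $v^{n+1}$ be the solution whose bottom trace is $g$ on $I$ and that of $v^n$ elsewhere. For $n$ odd, let $v^{n+1}$ be the solution whose right trace is $0$ on $I'$ and that of $v^n$ elsewhere. By (b) and induction, the trace is changed by at most $2^{-n}\|g\|_{L^2}$ at step $n$. By (a), all the $v^n$ stay small, and they converge to a solution $v$ with $\|v\|_\Delta\le2C_\vartheta\|g\|_{L^2}$. Its bottom trace is $g$ on $I$ and its right trace vanishes on $I'$. Uniqueness in the reflected form of \eqref{volt} gives $v=0$ for $Y\ge Y_1-\vartheta$.
\end{proof}

\section{Gluing local blow-up solutions}\label{secglue}

This section contains the proof of Theorem \ref{glue}. We first cross one point of $\Gamma$, then exhaust $D$.

For $O$ open, a solution in $D\cap O$ is called {\it admissible} if it is unbounded near each point of $\Gamma\cap O$ and equals $\pm u_z$ near each $z\in N\cap O$. Given a level $Y_b$, and $X_a$ with $Y_b<h(X_a)<\infty$, a {\it solution up to $X_a$} is a solution in $D\cap\{Y\ge Y_b,\ X<X_a+\delta\}$, for some $\delta>0$, which is admissible for $Y>Y_b$. An extension of it must agree with it for $X<X_a+\delta'$, for some $\delta'>0$.

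\subsection{Crossing one point}

\begin{prop}[Crossing a point with small bottom data]\label{cross}
For every $z=(X_z,Y_z)\in\Gamma$, there is $X^\flat<X_z$ with the following property. If $X_a\in(X^\flat,X_z)$, $Y_b<h(X_a)$ and $\e>0$, then every solution $u$ up to $X_a$ has an extension up to $X_z$ such that $\|u_X(\cdot,Y_b)\|_{L^2(X_a,X_z)}<\e$.
\end{prop}

\begin{proof}
Take $z$ as the origin, and let $\bu=\pm u_z$ have $\theta=1$. Let $X^\flat=h^{-1}(Y^\flat)$, with $Y^\flat$ as in Corollary \ref{ext}. We take it so close to $0$ that the arc $X^\flat<X<0$ of $\Gamma$ contains no characteristic point and no point of $N$.

\medskip
\emph{Step 1: Reaching the origin.} Pick a point of $\Gamma$ slightly to the right of $X_a$. Changing $u$ into $-u$ if needed, we may assume that $u$ and $\bu$ have the same sign there. Proposition \ref{comp} gives $(X_0,Y_0)\in\Gamma$, with $X_0>X_a$ as close to $X_a$ as we wish. We can then choose $X_0'\in(X_0,0)$ such that $u$ is defined up to $X_0'$ and $\|u_X(\cdot,Y_b)\|_{L^2(X_a,X_0')}<\e/2$.

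Keep $u$ on $\{X\le X_0',\ Y\le Y_0\}$. Extend it to $[X_0',0]\times[Y_b,Y_0]$ by Lemma \ref{goursat}, with constant data on the bottom side. Then $v_0=(u-\bu)(\cdot,Y_0)$ belongs to $H^1(X_0,0)$ and vanishes at $X_0$. Proposition \ref{large} extends $u$ as $\bu+v$ to $D\cap\{Y\ge Y_0,\ X\le0\}$. From now on, constants may depend on this solution, but not on $\mu$.

\medskip
\emph{Step 2: Choice of a scale.} For $\mu$ small and $\lambda=\lambda(\mu)$, let $J_\mu=(h^{-1}(-\mu),-\lambda/2)$. For $X\in J_\mu$, set
\[
H_\mu(X)=\int_{Y_0}^{-\mu}\bu^{p-1}|v|(X,Y)\,dY .
\]
By \eqref{mor} and the Cauchy--Schwarz inequality, $H_\mu(X)^2\le M(X)\,\big|\log(\mu-|h(X)|)\big|$. By Proposition \ref{resc}, $X\in J_\mu$ implies $|h(X)|<\mu<3|h(X)|$. For $\mu_0$ small, Fubini's theorem therefore gives
\[
\int_0^{\mu_0}\|H_\mu\|_{L^2(J_\mu)}^2\frac{d\mu}{\mu|\log\mu|}\le C\int_{h^{-1}(-\mu_0)}^0M(X)\,dX<\infty .
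\]
Since $\frac1{\mu|\log\mu|}$ is not integrable at $0$, we have $\|H_\mu\|_{L^2(J_\mu)}\to0$ along a sequence $\mu\to0$. We restrict $\mu$ to this sequence. The equation gives $|v_X(X,-\mu)|\le|v_0'(X)|+CH_\mu(X)$. Hence, for some $X_c\in h^{-1}(-\mu)+(\frac{\vartheta\lambda}2,\vartheta\lambda)$,
\begin{equation}\label{good}
\|v_X(\cdot,-\mu)\|_{L^2(J_\mu)}=o(1)\qquad\text{and}\qquad\lambda^{1/2}H_\mu(X_c)=o(1).
\end{equation}

\emph{Step 3: Removing the perturbation.} The rescaling \eqref{deflam} multiplies $\|v_X\|_{L^2(dX)}$ by the small factor $(\lambda\mu)^{a/2}\lambda^{1/2}$. By Proposition \ref{resc}, we may thus apply Proposition \ref{control}. Scaling back, we get a solution $\bu+\hat v$ in $\Delta_\mu=D\cap\{Y\ge-\mu,\ X\le-\lambda/2\}$ such that
\[
\hat v(X,-\mu)=v(X,-\mu)\ \text{ for }X\le X_c,\qquad\hat v=0\ \text{ for }Y\ge Y_d:=h(-\lambda/2)-\vartheta\mu .
\]
Moreover, $\sup_Y\|\hat v_X\|_{L^2}=o(1)$ by \eqref{good}, so $\hat v=o(\lambda^{1/2})$ uniformly.

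We now define the extension. We keep $u$ on $\{Y\le-\mu,\ X\le X_c\}$, we take $\bu+\hat v$ on $\Delta_\mu$, and we take $\bu$ on $\{Y\ge Y_d\}$. In $\{X\le0\}$, three rectangles remain:
\[
R_1=[-\lambda/2,0]\times[-\mu,Y_d],\qquad R_2=[X_c,0]\times[Y_0,-\mu],\qquad R_3=[X_c,0]\times[Y_b,Y_0].
\]

\emph{Step 4: Filling the rectangles.} We solve the Goursat problem in $R_1$, $R_2$, $R_3$ in this order, each time from the left and top sides. This goes backward in time, so Lemma \ref{goursat} does not apply. We use instead that the width is at most $2\lambda$.

Let $q$ denote the unknown minus $\bu$ in $R_1$ and $R_2$, and the unknown itself in $R_3$. In the rectangle at hand, let $q_l(Y)$ be the value of $q$ on the left side, and $g(X)$ that of $q_X$ on the top side. Note that $q_l$ is bounded uniformly in $\mu$.

On $R_1\cup R_2$, we have $\sigma\asymp|Y|\ge\mu/3$. By \eqref{size}, $\bu^{p-1}\asymp\mathcal V(Y):=\varrho(|Y|)Y^{-2}$ there. On $R_3$, we set $\mathcal V=1$. In all cases $\int\mathcal V\,dY\le C/\lambda$, and $|q_{XY}|\le C\mathcal V|q|$ as long as $|q-q_l|\le1$. So $\omega(X)=\sup_Y|q_X|$ satisfies
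\[
\omega(X)\le|g(X)|+C\int\mathcal V|q_l|\,dY+\frac C\lambda\int_{X'<X}\omega(X')\,dX' .
\]
By Gronwall's lemma,
\[
\|\omega\|_{L^2}\le C\|g\|_{L^2}+C\lambda^{1/2}\int\mathcal V|q_l|\,dY .
\]
The right-hand side is $o(1)$ in each case:

- in $R_1$, because $g=0$ and $q_l=o(\lambda^{1/2})$;

- in $R_2$, by \eqref{good} and the bounds in $\Delta_\mu$ and $R_1$;

- in $R_3$, by the bound in $R_2$, and because $\|\bu_X(\cdot,Y_0)\|_{L^2(X_c,0)}\to0$.

\noindent Hence $q-q_l=o(\lambda^{1/2})$. For $\mu$ small, the solution therefore exists in the three rectangles, and $\|u_X(\cdot,Y_b)\|_{L^2(X_c,0)}<\e/2$.

Finally, for $\delta$ small, local existence solves the Goursat problem in $[0,\delta]\times[Y_b,Y_d]$, with $\bu$ on the top side. The resulting solution equals $\bu$ near the origin and differs from $\bu$ by a bounded function in $\{Y\ge Y_0\}$. It is therefore admissible, which ends the proof.
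\end{proof}

\subsection{Exhausting the domain}

\begin{proof}[Proof of Theorem \ref{glue}]
For $z=(X_a,Y_b)\in D$, write $D(z)=D\cap\{X<X_a,\ Y>Y_b\}$.

\medskip
{\bf Part 1: Extension to the right.} Let $u$ be admissible in $D(z')$, and let $z=(X_a,Y_b)\in D(z')$. We show that some admissible solution in $D\cap\{Y>Y_b\}$ equals $u$ in $D(z)$. If $X_a\ge X_+$, this follows from Lemma \ref{goursat}. Otherwise, $u$ is a solution up to $X_a$.

Given $\e>0$, consider the set of $X'\in[X_a,X_+)$ such that $u$ has an extension up to $X'$ with $\|u_X(\cdot,Y_b)\|_{L^2(X_a,X')}<\e$. It is an interval containing $X_a$, open on the right. If its supremum were smaller than $X_+$, Proposition \ref{cross} would show that the supremum belongs to it, a contradiction. So this set is $[X_a,X_+)$.

Apply this fact repeatedly along a sequence $X_n\uparrow X_+$, with $\e=2^{-n}$. We get an admissible solution in $D\cap\{Y\ge Y_b,\ X<X_+\}$ with $u_X(\cdot,Y_b)\in L^2(X_a,X_+)$. If $X_+=\infty$, we are done. If not, continue $u(\cdot,Y_b)$ by a constant beyond $X_+$, and use Lemma \ref{goursat} in the rectangles $[X_{n+1},X_++n]\times[Y_b,h(X_n)]$. By uniqueness, these solutions agree with each other and with $u$. Since $h(X_n)\to\infty$, they provide the extension.

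\medskip
{\bf Part 2: Alternating the two directions.} By reflection, Part 1 also provides an extension to $D\cap\{X<X_a\}$. Choose $z_0\in D$ so close to a point $z$ of $\Gamma\setminus N$ that $u_z$ is admissible in $D(z_1)$, where $z_1=z_0+(\delta,-\delta)$ and $\delta\in(0,1)$ is small. Put $z_n=z_0+(n,-n)$ for $n\ge2$.

Suppose that $u^{(n)}$ is admissible in $D(z_{n+1})$, starting with $u^{(0)}=u_z$. Extend it to the right from the midpoint of $z_n$ and $z_{n+1}$. Then extend the result to the left from the point which has the abscissa $X$ of $z_{n+2}$ and the ordinate $Y$ of $z_n$. This gives $u^{(n+1)}$, admissible in $D(z_{n+2})$ and equal to $u^{(n)}$ in $D(z_n)$. The sets $D(z_n)$ exhaust $D$, and the limit of $u^{(n)}$ is the required solution.
\end{proof}

\section{Prescribing the characteristic set}\label{secpres}

We treat general sets first, then make the data compactly supported when the set is finite.

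\subsection{Locally finite sets}

\begin{proof}[Proof of Corollary \ref{curve}]
Around the points $x_0\in S$, choose pairwise disjoint intervals $[x_0-\delta,x_0+\delta]\subset O$, with $\delta=\delta(x_0)<\hat T(x_0)$. We modify $T_*$ in each of them.

Take $(x_0,\hat T(x_0))$ as the origin. Place there, by translation, the solution $u$ of (iv) with parameters $\hat k(x_0)$ and $\hat\zeta(x_0)$. For $\mu$ small, let $u^-$ be the flat solution of Proposition \ref{resc}, scaled back to the original variables. The curves of $u$ and $u^-$ coincide for $-\mu\le Y\le-\mu/2$. Consider the curve which follows that of $u$ for $-\mu\le Y\le0$ and that of $u^-$ for $Y\le-\mu/2$. It carries a local blow-up solution at each point, and it is $C^1$ with $|dt/dx|<1$ for $x<0$.

The data of a flat solution are those of $u_*$ for $|x|\ge10$. Hence, for $x\le-C\mu$, our curve is the spacelike straight line $Y/\mu=X/\lambda$. As $\mu\to0$, the slope of the chord joining its point at $x=-2C\mu$ to the graph of $T_*$ at $x=-\delta$ tends to a limit in $(-1,1)$. So, for $\mu$ small, we can connect the line to the graph of $T_*$ over $[-\delta,-2C\mu]$, smoothly and with slope in $(-1,1)$. By reflection, we do the same for $x>0$.

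We obtain a continuous function $T>0$, equal to $T_*$ on $S$ and outside $O$, which is $C^1$ with $|T'|<1$ outside $S$. On the smooth parts, local blow-up solutions are given by (v), applied to a smooth extension of a small arc. Theorem \ref{glue}, with $N=\{(x,T(x))\mid x\in S\}$, yields a solution with blow-up curve $T$ and with the required $k$ and $\zeta_0$ on $S$. The other points are non-characteristic, since $|T'|<1$ there.

By \eqref{signs} and (iii), the signs $\theta$ on $S$ obey the same rule \eqref{cond} as $\hat\theta$. So $\theta=\hat\theta$ on $S$, after changing $u$ into $-u$ if necessary.
\end{proof}

\begin{proof}[Proof of the equivalence in Theorem \ref{main}]
The conditions are necessary by (i), (iii) and \eqref{signs}. For the converse, apply Corollary \ref{curve} to the piecewise affine interpolation $T_*$ of $\hat T$, taken constant on the unbounded components of $\R\setminus S$. If $S=\emptyset$, take $T_*=1$.
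\end{proof}

\subsection{Finite sets and compactly supported data}

\begin{lem}[Removing the characteristic points on a half-line]\label{cut}
Let $u$ be a blow-up solution of \eqref{nlw}, $x_1\in\RR$ and $c=x_1+T(x_1)$. For $\delta>0$ small, the data can be modified on $(c,\infty)$ so that they vanish on $(c+2\delta,\infty)$, and so that the new solution $\tilde u$ has no characteristic point in $[x_1,\infty)$. Moreover, $\theta(x_1)\tilde u\ge0$ for $x+t\ge c+2\delta$, and $T,k,\zeta_0,\theta$ are unchanged on $(-\infty,x_1]$.
\end{lem}

The last assertion of Theorem \ref{main} follows by applying this lemma at a point to the right of $S$, then its reflection at a point to the left of $S$.

\begin{proof}
The solution is unchanged in $\{x+t\le c\}$, which contains the backward cones of the points $(x,T(x))$ with $x\le x_1$. This gives the last statement.

Assume $\theta(x_1)=1$. By (iii), there is $M\ge|u_0(c)|$ such that $u\ge-M$ on the segment $\{x+t=c,\ 0\le t<T(x_1)\}$. On $(c,\infty)$, take
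\[
\tilde u_0(x)=u_0(c)\Big(1-\frac{x-c}\delta\Big)_+,\qquad\tilde u_1=\frac{4M+4}\delta\,\mathbf 1_{[c+\delta,c+2\delta]} .
\]
For $x+t\ge c$, we have $\tilde u=\ell+\frac12\iint f(\tilde u)$, where the integral is over the part of the backward cone lying in $\{x+t\ge c\}$. Here $\ell$ is given by d'Alembert's formula if $x-t\ge c$. Otherwise,
\[
\ell(x,t)=u(z)+\tfrac12\big(\tilde u_0(x+t)-u_0(c)\big)+\tfrac12\int_c^{x+t}\tilde u_1,
\]
where $z$ is the point of $\{x+t=c\}$ with the same value of $x-t$. Thus $\ell\ge-2M$ everywhere, and $\ell\ge2$ in $\Sigma=\{x-t\le c+\delta,\ x+t\ge c+2\delta\}$.

The part of the domain of $\tilde u$ where $c\le x+t\le c+2\delta$ lies in $\{x-t>x_1-T(x_1)\}$, so its area is $O(\delta)$. For $\delta$ small, a continuity argument gives $\tilde u\ge-2M-1$ there, and this strip contributes at least $-1$ to $\frac12\iint f(\tilde u)$. For $x-t\ge c+\delta$, the data in the cone are nonnegative, so $\tilde u\ge0$. A second continuity argument then gives $\tilde u\ge1$ in $\Sigma$.

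So $\tilde u$ is bounded from below in $\{x+t\ge c\}$. By \eqref{strict} and \eqref{exp}, no point $x>x_1$ is characteristic. This completes the proof of the lemma and of Theorem \ref{main}.
\end{proof}

\begin{nb}
The lemma also gives uniformly local data for infinite sets, under a uniform version of \eqref{sep}. Assume \eqref{cond}, that $\inf\hat T>0$, that $(\hat k,\hat\zeta)$ takes finitely many values, and that the intervals $B_x=\{x'\mid|x'-x|\le(1+\e)\hat T(x)\}$, $x\in S$, are disjoint for some $\e>0$. For each value of $(\hat k,\hat\zeta)$, apply the lemma on both sides of the solution of (iv), dilated so that $T(0)=1$. This gives a solution with $\cS=\{0\}$ and data supported in $(-1-\e,1+\e)$. Dilate and translate these data onto the $B_x$, give them the appropriate signs, and add them. The sum belongs to $H^1_{\rm loc,u}\times L^2_{\rm loc,u}$. Above each $B_x$, in its domain of dependence, the solution is the corresponding block. In each remaining region, it has zero Cauchy data and null data of one sign, so it keeps that sign. Hence $\cS=S$.
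\end{nb}

\appendix
\section{Structure of flat solutions}\label{app}

\begin{proof}[Proof of Proposition \ref{flat}]
Put $e_1=|\ell_1'(X)|$ and $e_2=|\ell_2'(Y)|$. These functions have compact support, and $\|\ell\|_{L^\infty}+\|e_1\|_{L^1}+\|e_2\|_{L^1}\le C\e$. Let $b=a+1$ and $\nu=\min(a,\frac12)$.

\medskip
\emph{Step 1: A system along the characteristics.} The function $\bu-\ell$ belongs to $C^1\cap H^2_{\rm loc}$. As long as it is at least $\kappa_0$, write it as $\kappa_0\phi^{-a}$, and set
\[
P=\phi_X,\qquad Q=-\phi_Y,\qquad r=P/Q,\qquad m=(1+\ell\phi^a/\kappa_0)^p .
\]
Equation \eqref{null} becomes $\phi\,\phi_{XY}=b(m-PQ)$. The derivatives $D_1=-P^{-1}\partial_X$ and $D_2=Q^{-1}\partial_Y$ point to the future and satisfy $D_i\phi=-1$. We have
\begin{equation}\label{PQ}
D_2\log P=D_1\log Q=\Theta:=\frac b\phi\Big(\frac m{PQ}-1\Big),\qquad[D_2,D_1]=\Theta(D_2-D_1).
\end{equation}
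Let $\Xi=\Theta+b/\phi$ and
\[
A=(D_1-D_2)\log P=D_1\log r,\qquad B=(D_2-D_1)\log Q=-D_2\log r .
\]
Differentiating $\Theta$ gives
\begin{equation}\label{Th}
D_1\Theta=\frac\Theta\phi+\Xi(D_1\log m-A-2\Theta),\qquad D_2\Theta=\frac\Theta\phi+\Xi(D_2\log m-B-2\Theta).
\end{equation}
Applying the commutator in \eqref{PQ} to $\log P$ and to $\log Q$, we deduce
\begin{equation}\label{AB}
\begin{aligned}
D_2A&=\Xi\big(B-A+(D_1-D_2)\log m\big)-\Theta A,\\
D_1B&=\Xi\big(A-B+(D_2-D_1)\log m\big)-\Theta B .
\end{aligned}
\end{equation}
These equations hold on almost every characteristic. Since $\phi\le1$,
\begin{equation}\label{m}
|(D_1-D_2)\log m|\le C\phi^\nu(e_1+e_2),\qquad|D_2\log m|\le C\phi^\nu e_2+C\e\phi^{\nu-1}
\end{equation}
whenever $P,Q\ge\frac12$. On $t=-1$, we have $\phi=P=Q=1$ and $\Theta=O(\e)$. Also $A=B=0$ there, because $D_1-D_2$ is tangent to that line.

\medskip
\emph{Step 2: A comparison argument.} We work in a closed backward cone contained in the domain of $\bu$, up to a time until which
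\begin{equation}\label{boot}
\tfrac12\le P,Q\le2\qquad\text{and}\qquad|\Theta|\le\tfrac14\phi^{\nu-1}.
\end{equation}
Then $\phi\le1$ and $|\phi\,\Xi-b|\le\frac14$. By \eqref{AB} and \eqref{m},
\begin{equation}\label{sub}
D_2|A|\le\Xi(|B|-|A|)+|\Theta||A|+C\phi^{\nu-1}(e_1+e_2),
\end{equation}
and symmetrically for $D_1|B|$.

Fix a point $z_0=(X_0,Y_0)$ of this region, and let $\phi_0=\phi(z_0)$. In the backward cone of $z_0$, we have $\phi\ge\phi_0+\frac12(X-X_0)+\frac12(Y_0-Y)$. Hence the function
\[
W=\int_X^\infty(\phi_0+X'-X_0)^{\nu-1}e_1(X')\,dX'+\int_{-\infty}^Y(\phi_0+Y_0-Y')^{\nu-1}e_2(Y')\,dY'
\]
satisfies $D_iW\ge c\,\phi^{\nu-1}e_i$ there. Set
\[
\bar A=C_1\phi^\nu e_1+C_2W\exp(-\phi^\nu/\nu),\qquad\bar B=C_1\phi^\nu e_2+C_2W\exp(-\phi^\nu/\nu).
\]
The terms containing $W$ cancel in $\bar B-\bar A$. Using $D_2e_1=0$ and $b-\nu\ge1$, we find
\[
D_2\bar A-\Xi(\bar B-\bar A)-|\Theta|\bar A\ge\phi^{\nu-1}\Big(\tfrac12C_1e_1+\big(cC_2-(b+1)C_1\big)e_2\Big).
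\]
So, for $1\ll C_1\ll C_2$, the pair $(\bar A,\bar B)$ satisfies the reverse of \eqref{sub} and of its symmetric version. As $\Xi>0$, the functions $(|A|-\bar A)_+$ and $(|B|-\bar B)_+$ have derivatives along $D_2$ and $D_1$, respectively, bounded above by a constant times their sum. They vanish at $t=-1$. Gronwall's lemma for their integrals over the time sections of the cone shows that they vanish almost everywhere.

In the cone, $W\le W(z_0)=K(z_0)$, where $K$ is the continuous function
\[
K(X,Y)=\int_0^\infty(\phi(X,Y)+\tau)^{\nu-1}\big(e_1(X+\tau)+e_2(Y-\tau)\big)\,d\tau\le C\e\phi^{\nu-1}.
\]
Letting $z_0$ range over a countable dense set, we get almost everywhere
\begin{equation}\label{ABK}
|A|\le C\phi^\nu e_1+CK,\qquad|B|\le C\phi^\nu e_2+CK .
\end{equation}

\emph{Step 3: Closing the bootstrap.} Since $2\Xi\ge1/\phi$, we deduce from \eqref{Th}, \eqref{m} and \eqref{ABK} that
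\[
D_2|\Theta|\le C\phi^{\nu-1}e_2+C\e\phi^{\nu-2}.
\]
Integration gives $|\Theta|\le C\e\phi^{\nu-1}$, and then \eqref{PQ} gives $P,Q=1+O(\e)$. This improves \eqref{boot}, so all these bounds hold in the whole domain of $\bu$.

As $\phi_t=-\frac12(P+Q)$, the solution blows up. The Lipschitz function $\phi$ vanishes on $\Gamma$, because $\bu$ is unbounded near each of its points. It follows that $h(X)=X+O(\e)$, that the difference quotients of $h$ are $1+O(\e)$, and that $\phi=(1+O(\e))\sigma$.

\medskip
\emph{Step 4: The tangent field.} Since $\phi\asymp h(X)-Y$,
\[
K(X,Y)\le C\int_0^\infty\tau^{\nu-1}\big(e_1(X+\tau)+e_2(h(X)-\tau)\big)\,d\tau .
\]
This is a function of $X$ alone, of norm $O(\e)$ in $L^1(-10,10)$. In the same way, $K$ is bounded by such a function of $Y$. With \eqref{ABK}, this gives the first two inequalities in \eqref{field}. The third holds because $(\partial_X+r\partial_Y)\bu=\ell_1'+r\ell_2'$ and $\bu\ge\kappa_0/2$.

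The majorants of $\partial_X\log r$ and $\partial_Y\log r$ are locally integrable functions of one variable, so $r$ extends continuously to $\Gamma$. The level curves of $\phi$ have slope $r$ and converge to $\Gamma$. Hence $h$ is $C^1$ and $h'=r$ on $\Gamma$, which completes the proof.
\end{proof}

\end{document}
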